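\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Claim}[Th]{Claim}
\numberwithin{equation}{section}
\def\inv{^{-1}}
\def\str#1{\langle#1\rangle}
\def\eps{\varepsilon}
\def\om{\omega}
\def\cR{\mathcal R}
\def\Tw{\operatorname{Tw}}
\def\Mc{\operatorname{Mc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On the primitive length in a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $F=F_n$ be a free group of finite rank $n\ge2$ with a basis
$X=(x_1,\ldots,x_n)$. An element of $F$ is {\it primitive} if it belongs to
some basis. The {\it primitive length} $l_P(w)$ of $w\in F$ is the least number
of primitive elements whose product is $w$, and the supremum of these numbers
is the {\it primitive width} of $F$.

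Bardakov, Shpilrain and Tolstykh \cite{BST} proved that the primitive width of
$F$ is infinite, and that so is its width with respect to palindromes. They
asked whether the two lengths can be computed (their Problems 1 and 2), and
whether the function $N\mapsto\max\{l_P(w):|w|=N\}$ is recursive. Their lower
bounds have since been refined by means of quasimorphisms. In particular,
Brandenbursky and Marcinkowski \cite{BM} showed that $l_P(w^k)$ grows linearly
in $k$ unless $w$ lies in a proper free factor; see also \cite{FW}. The
question about palindromes was recently answered in the affirmative, among
others by Liao \cite{Liao} and by Diekert, Frid, Natterer and Thumm
\cite{DFNT}.

Less has been known about the exact value of $l_P$. Whitehead's algorithm
decides whether $l_P(w)\le1$, and Clifford and Goldstein \cite{CG} decide
whether a finitely generated subgroup contains a primitive element. For $n=2$,
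Nielsen's commutator criterion describes bases by equations, so Makanin's
algorithm \cite{Mak} computes $l_P$. No such description exists for $n\ge3$,
where the set of primitive elements is not even first-order definable
\cite{KM}. As far as we know, Problem 1 of \cite{BST} has remained open for
every $n\ge3$.

The aim of this paper is to pass from the unboundedness of $l_P$ to its exact
value: {\it the primitive length is computable in $F_n$ for every $n$}
(Corollary \ref{length}). We prove more. {\it It is decidable whether a finite
system of equations over $F_n$ has a solution in which prescribed tuples of
variables are bases} (Theorem \ref{main}). One may also require variables to
lie in free factors spanned by parts of these bases. It follows that all
distances in the free factor graph are computable; Ascari \cite{Asc} had
obtained this for distances up to three, and in some cases four.

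In Section 1 we treat equations whose variables must be read along paths in
graphs that are themselves unknown. Sections 2 and 3 prepare the key step,
which is carried out in Section 4: if two bases in a solution are very far
apart in the free splitting graph, then applying an automorphism to selected
subwords gives a solution in which they are closer. Bases at a bounded distance
can be compared inside free factors of smaller rank. In Section 5 this leads to
an induction on the rank, which ends with the equations of Section 1.

The scheme is a shortening argument in the spirit of Rips and Sela \cite{RS},
and cutting words at locally defined points is a standard device for word
equations \cite{Pl,DGH}. Theorem \ref{levels} is a variant of a theorem of
Handel and Mosher on filling paths \cite{HM3}, and Lemma \ref{bcc} is a form of
Cooper's bounded cancellation lemma \cite{Coo}. The square complex of Section 3
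is an enlargement of Guirardel's core \cite{Gui}, which we collapse as in the
Rips machine. We prove the versions that we need. The results of
\cite{DGH,Lot,HM,BF,GL,MSTW} that we quote without proof are stated where they
are used.

Our method leaves two questions open.
\medskip

\noindent{\bf Problem 1.} What is the complexity of computing $l_P$? Our proof
gives no useful bound. It also gives a separate algorithm for each $n$,
depending on finitely many constants that we have not made explicit.
\medskip

\noindent{\bf Problem 2.} Does Theorem \ref{main} remain true if inequations,
or arbitrary rational constraints, are allowed?

\section{Equations with path constraints}

Throughout the paper $n$ is fixed. A quantity is {\it bounded} if it is at most
a computable function of the size of the data at hand, and $O(\cdot)$ hides
constants that depend only on $n$. We identify elements of free groups with
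reduced words. A {\it graph over} a basis is a finite graph whose edges are
labelled by letters of that basis, and $|G|$ is the number of edges of $G$. A
path is {\it legal} if its label is reduced, and a graph is {\it folded} if all
reduced paths are legal. Our graphs come with a set of {\it nodes}, containing
all vertices of valence other than two, which cuts them into {\it arcs}. An arc
and its label are denoted by the same letter.

A {\it path system} consists of finitely many variables, equations with
constants in $F$, graphs whose arcs are labelled by variables, and constraints.
Each constraint requires a variable to be equal in $F$ to the label of some
path between two given nodes of one of the graphs. Call a solution {\it good}
if it assigns nonempty words to the arcs and the resulting graphs over $X$ are
folded and {\it pure}: whenever a closed path reads a power $\rho^t$, its
initial subpath reading $\rho$ is closed. The Stallings graph of a free factor
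is pure, and so are its subgraphs.

\begin{Th}\label{paths}
There is an algorithm which halts on every path system, accepts it if it has a
good solution, and rejects it if it has no solution.
\end{Th}

\begin{proof}
Diekert, Guti\'errez and Hagenah \cite{DGH} proved that solvability of finite
systems of equations with rational constraints in finitely generated free
groups is decidable. This covers path systems without arcs. We argue by
induction on the number of arcs.

\begin{Lem}\label{longest}
Let $e$ be a longest arc in a good solution. There is a solution with the same
values on all arcs in which each constraint is witnessed by a path traversing
$e$ a bounded number of times.
\end{Lem}

\begin{proof}
Using new variables, write the equations in the form $w=uv$, where $u,v,w$ are
variables, letters of $X$ or their inverses, and $uv$ has no cancellation in
the given solution. Let $L=|e|$, and let $q$ be the least period of $e$. By the
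critical factorization theorem \cite[Chapter 8]{Lot} we can write $e=e_1e_2$
with $|e_1|<q$, so that every nonempty word which is suffix-comparable with
$e_1$ and prefix-comparable with $e_2$ has length at least $q$.

Call an occurrence of $e$ in a word $w$ {\it admissible} if $3q>L$, or if no
occurrence of $e$ starts exactly $q$ letters earlier. Its point between $e_1$
and $e_2$ is a {\it marker} of $w$, provided that it is at distance at least
$2L$ from both ends of $w$. Markers of $w\inv$ also count as markers of $w$.
Being a marker depends only on the $2L$ letters on either side. We need three
properties.

(a) {\it At most $26$ markers lie within distance $2L$ of a given point.}
Indeed, admissible occurrences of $e$ start at least $L/3$ apart. This is clear
if $3q>L$. Otherwise, two occurrences at most $L-q$ apart are shifted by a
multiple of $q$ and have a $q$-periodic union, so the second is not admissible.

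(b) {\it Only boundedly many vertices of the graphs occur as markers of legal
paths.} We call these vertices {\it states}. Let $p_1<p_2<\cdots$ be interior
vertices of a directed arc $f$ which are markers for occurrences of $e$ in the
direction of $f$. The word between $p_i$ and $p_{i+1}$ is suffix-comparable
with $e_1$ and prefix-comparable with $e_2$, so $p_{i+1}-p_i\ge q$. As
$|f|\le L$, there are at most three such vertices if $3q>L$. If $3q\le L$ and
$p_5$ exists, then $p_1\le p_3-2q$ and $p_3+q\le p_5-q<p_1+|e_2|$. So $f$ is
$q$-periodic on $[p_3-2q,p_3+q]$, and the occurrence at $p_3$ is not
admissible, a contradiction.

(c) {\it In a legal path, a subpath with no marker in its interior crosses a
given edge of $e$ at most $C$ times, for an absolute constant $C$.} Only
boundedly many traversals of $e$ are within $4L$ of the ends of the path; we
ignore these. If $3q>L$, every other traversal contains a marker. Let $3q\le L$,
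and consider two traversals in the same direction. Move back from the second by
steps of $q$ letters, as long as $e$ occurs. If we do not stop at a marker
before passing the first traversal, then the closed path from the beginning of
the first to the beginning of the second reads a power of the prefix of $e$ of
length $q$. By purity this prefix is closed, which is impossible as $q<L$.

A {\it block} is a word between two consecutive markers. If the value of a
variable $w$ has markers, cut it at the first and the last, writing
$w=w^-\hat ww^+$, and regard $\hat w$ as an element of the free group on the
blocks. Otherwise put $\hat w=1$ and leave $w$ unchanged in what follows. The
latter applies to all arcs and to the letters of $X$.

By (a), each equation $w=uv$ gives an equation $\hat w=\hat uc\hat v$, where
$c$ is a fixed product of at most $27$ blocks. Any solution of these new
equations, with the ends $w^\pm$ kept, solves the original ones. Form the
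automaton on the states in which a block leads from $p$ to $p'$ if it labels a
path from $p$ to $p'$ crossing a fixed edge of $e$ at most $C$ times. By (c),
each constraint on a variable $g$ with markers is witnessed by the acceptance
of $\hat g$ between two particular states.

By (b), the blocks fall into boundedly many classes according to their
transitions. Keep the blocks that occur in the words $c$, and replace every
other block by a representative of its class, respecting inverses. We obtain a
solvable system with rational constraints, of bounded size, over a free group
of bounded rank. There are finitely many such systems, and by \cite{DGH} we can
determine the solvable ones and find a solution of each. Hence ours has a
solution with accepting paths of bounded length. Substituting words for blocks
proves the lemma.
\end{proof}

Now form all systems obtained by deleting an arc $e$ and replacing each
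constraint on a variable $g$ in its graph by an equation
$g=g_0e^{\pm1}g_1\cdots e^{\pm1}g_k$, with $k$ up to the bound of the lemma and
with the corresponding constraints on the $g_i$ in the smaller graph. A
solution of one of these solves the original system. If the original system has
a good solution, then so does one of these. We accept if and only if one of
them is accepted.
\end{proof}

\section{Foldings of marked graphs}

In Sections 2--4, $B$ is a free group of rank $r$, where $2\le r\le n$, with a
basis $z$, rose $R$ and Cayley tree $T$. A {\it free splitting} is a minimal
action of $B$ on a tree with trivial edge stabilizers and no fixed point. The
vertices of the {\it free splitting graph} are the one-edge free splittings,
two being adjacent if they have a common refinement. Let $d$ be its metric. A
{\it marked graph} is a finite graph whose fundamental group is identified with
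$B$. Each edge of its core defines a one-edge splitting, and $d(G,G')$ denotes
the largest distance between such splittings of $G$ and of $G'$. The distance
between two bases is that between their roses.

A graph over $z$ is marked if its morphism to $R$ is a homotopy equivalence.
This morphism is then a composition of Stallings folds, each identifying two
edges. We call a marked graph over $z$ {\it foldable} if every vertex has two
outgoing edges with different labels. Folds preserve this property. The
vertices of valence at least three cut a foldable graph into at most $3r-3$
{\it natural arcs}, all legal. A single fold moves a graph by $O(1)$. We use
two further facts.

\smallskip
(A) {\it If $G''\to G'\to G$ are foldable graphs in a sequence of folds, then}
$d(G,G')+d(G',G'')\le d(G,G'')+O(1)$.
\smallskip

This holds because the free splitting graph is hyperbolic \cite{HM} and such
sequences are uniform reparametrized quasi-geodesics \cite[Appendix A]{BF}.

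\smallskip
(B) {\it If, under a change of marking $G'\to G$, the midpoint of an edge of
the core of $G$ has $N$ preimages, then $d(G,G')=O(N)$.}
\smallskip

Indeed, factor the map into folds. The edges containing the preimages keep
their splittings until two of them are identified, and this happens fewer than
$N$ times. Blowing up vertex groups to roses, we may apply (B) to equivariant
maps between free splittings.

A subgroup of $B$ {\it fills} if it lies in no proper free factor. We say that
a word $\om'$ {\it fills over} $\om$ if a segment of $T$ labelled $\om'$
contains at least ten non-overlapping translates $g_iI$ of a segment $I$
labelled $\om$, such that the elements $g_i\inv g_j$ generate a filling
subgroup.

\begin{Th}\label{levels}
There is a constant $D_0\ge1$ with the following property. If $G'\to G$ is a
morphism of foldable graphs with $d(G,G')\ge D_0$, and $f$ is a natural arc of
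$G$, then some natural arc of $G'$ fills over $f$ and covers $G$.
\end{Th}

\begin{proof}
Fix an edge $x$ of $f$. For each natural arc of $G'$ that traverses $f$
completely at least ten times, take its subpath from the first to the last of
these traversals. Call these paths $p_1,\ldots,p_k$. Only $O(1)$ edges of $G'$
over $x$ lie outside them.

Let $K$ be a graph obtained from $G'$ by folding towards $G$. Form
$\Theta_j(K)$ from $p_j$ by identifying two edges over $x$ whenever they have
the same image in $K$. Let $A_j(K)$ be the smallest free factor of $B$
containing the image of $\pi_1\Theta_j(K)$, the base point being the origin of
$p_j$. If some $A_j(G)=B$, then the arc containing $p_j$ fills over $f$ and
covers $G$. So assume that all $A_j(G)$ are proper; we show that
$d(G,G')=O(1)$.

The factors $A_j(K)$ increase as $K$ is folded. Hence a sequence of folds from
$G'$ to $G$ splits into $O(1)$ stretches on which all of them are constant. It
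suffices to bound $d(H,H')$ for the ends $H'\to H$ of one stretch. For every
$K$ between $H'$ and $H$ we have $A_j(K)=A_j(H)=:A_j$. Let $\Delta_j(K)$ be the
image of $p_j$ in the covering of $K$ that corresponds to $A_j$. This lift of
$p_j$ factors through $\Theta_j(K)$. Therefore $\pi_1\Delta_j(K)=A_j$, and
distinct edges of $\Delta_j(K)$ over $x$ have distinct images in $K$.

The map $\Delta_j(K)\to\Delta_j(H)$ is a surjective homotopy equivalence.
Unless it is an isomorphism it folds two edges, and we can fold their images in
$K$. Starting from $K_0=H'$, pass from $K_{j-1}$ to $K_j$ by such folds until
$\Delta_j(K_j)\cong\Delta_j(H)$. This isomorphism persists under later folds.
Thus an edge of $H$ over $x$ has $O(1)$ preimages in $K_k$, and
$d(K_k,H)=O(1)$ by (B).

It remains to bound $d(K_{j-1},K_j)$. If $p_j$ misses an edge of $K_{j-1}$,
this edge is never folded, and (B) applies. Otherwise
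$\Delta=\Delta_j(K_{j-1})$ maps onto $K_{j-1}$, and we use an argument of Silva
and Weil \cite{SW}. Attach loops to $\Delta$ so as to get a marked graph, and
fold it to $K_{j-1}$. Each fold leaves the image of $\Delta$ unchanged, folds
it, or identifies two of its vertices. For each such identification, join
preimages of the two vertices in $\Delta$ by a new edge, mapped to a point. We
obtain a graph $\hat K\supset\Delta$ and a homotopy equivalence
$\hat K\to K_{j-1}$. There is at least one new edge, as $A_j\ne B$. Adding the
same edges to $\Delta_j(K_j)$ gives a homotopy equivalence $\hat K'\to K_j$.
The graphs $\hat K$ and $\hat K'$ share the splitting of a new edge, and under
both equivalences an edge over $x$ has one preimage. Now (B) completes the
proof.
\end{proof}

\begin{Lem}\label{bcc}
Let $H$ be a marked graph over $z$, and consider two lifts of a segment of $T$
to the universal cover of $H$. For any set $E$ of edges of $H$, there are at
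most $2|E|$ edges of the segment whose two lifts are distinct and both project
into $E$.
\end{Lem}

\begin{proof}
Fold $H$ to $R$. At each stage the two lifts intersect in a segment, possibly
empty. A fold identifies only edges with a common vertex, so it adds at most
two edges to this intersection. An edge as in the statement is added by a fold
that identifies two edges in the image of $E$. There are at most $|E|$ such
folds.
\end{proof}

In particular, two lifts agree except on initial and terminal parts of total
length at most $2|H|$. This gives the following.

\smallskip
(C) {\it If two subsegments of a segment of $T$ lift to the universal cover of
$H$ and overlap in more than $2|H|$ edges, then their union lifts.}
\smallskip

Let now $\om_0,\om_1,\ldots,\om_J$ be nonempty words, each filling over the
preceding one. The {\it depth} of a word, or of a legal path, is the largest
$s$ such that it contains $\om_s^{\pm1}$, and is $-1$ if there is no such $s$.
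Since $\om_{s+2}$ contains ten non-overlapping copies of $\om_{s+1}^{\pm1}$, we
have:

\smallskip
(D) {\it A concatenation of at most ten words of depth at most $s$ has depth at
most $s+1$.}

\begin{Lem}\label{cover}
For every $m$ there is a computable $c$ with the following property. Let
$\Delta$ be a subgraph of a marked graph $H$ over $z$, consisting of at most
$m$ legal arcs of depth less than $s$. Then every legal path in $\Delta$ of
depth at least $s+c$ covers the core of $H$.
\end{Lem}

\begin{proof}
We have $|\om_{i+1}|\ge10|\om_i|$. So, for a suitable $c$, there is
$i\in[s,s+c-2]$ such that no arc has length between $|\om_i|/(5m)$ and
$|\om_{i+2}|$. Let $E$ be the union of the arcs shorter than this range. A
subpath reading $\om_{i+2}^{\pm1}$ lies in $E$, apart from an initial and a
terminal piece of depth less than $s$. By (D), a path in $E$ reads
$\om_{i+1}$. As $|E|<|\om_i|/5$, Lemma \ref{bcc} shows that all copies of
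$\om_i^{\pm1}$ in this path pass through the same vertex of $H$ at a fixed
middle point of $\om_i$. The closed subpaths between these points generate a
filling subgroup, so they cover the core.
\end{proof}

\section{Automorphisms with prescribed values}

Let $V$ be a finite set. A {\it relation} is a triple $(e,g,e')$ with
$e,e'\in V$ and $g\in B$. A {\it twist} consists of an automorphism $\alpha$ of
$B$ and elements $a_e\in B$, $e\in V$. It {\it satisfies} $(e,g,e')$ if
$$
\alpha(g)=a_e\,g\,a_{e'}\inv .
$$
Let $\Tw(\cR)$ be the set of twists satisfying all relations in $\cR$. If
$\psi$ maps $V$ to the vertices of a $B$-tree, the {\it displacement} of
$(e,g,e')$ is the distance from $\psi(e)$ to $g\psi(e')$.

\begin{Th}\label{twist}
Let $S,S'$ be one-edge free splittings, and let $\psi,\psi'$ map $V$ to their
vertices. Suppose that all relations in a set $\cR$ have displacement at most
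$N$ in both $S$ and $S'$. Then $\Tw(\cR)$ contains a twist for which
$d(S,\alpha S')$ is at most a computable function of $|V|$ and $N$.
\end{Th}

We regard $\cR$ as a graph on $V$ with edges labelled by elements of $B$. Each
component has a {\it loop group}, formed by the labels of closed paths at a
chosen vertex. An automorphism occurs in some twist from $\Tw(\cR)$ if and only
if it acts on each loop group as a conjugation.

\begin{Lem}\label{chain}
The length of a strictly decreasing chain of sets $\Tw(\cR)$ is at most a
computable function of $|V|$. In particular, $\Tw(\cR)=\Tw(\cR_0)$ for some
$\cR_0\subseteq\cR$ of bounded size.
\end{Lem}

\begin{proof}
For a finitely generated subgroup $C\le B$, the McCool group $\Mc(C)$ consists
of the outer automorphisms of $B$ that have a representative fixing $C$
pointwise. Guirardel and Levitt \cite{GL} proved that strictly decreasing
chains of McCool groups have length at most a constant depending only on $B$.

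Choosing one relation to witness each strict inclusion, we may assume that the
sets $\cR$ are finite and increasing. Their components change fewer than $|V|$
times. While the components are constant, each loop group $C$ increases, and
the pair formed by $\Mc(C)$ and the centralizer of $C$ changes $O(1)$ times. If
$C\le C'$ give the same pair, then an automorphism that agrees with a given
conjugation on $C$ agrees with it on $C'$. So $\Tw(\cR)$ changes only when the
components or one of these pairs change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
By the lemma we may assume that $|\cR|$ is bounded. For each relation
$(e,g,e')$, join $(\psi(e),\psi'(e))$ to $g(\psi(e'),\psi'(e'))$ by an edge
path of length at most $2N$ in the square complex $S\times S'$. {\it Mark} the
edges of these paths and their translates. Let $N_1\ge1$ bound the number of
marked orbits.

Take a connected invariant cocompact subgraph of $S\times S'$ containing the
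marked edges and the points $(\psi(e),\psi'(e))$. Replace each of its fibres
over $S$ by its convex hull, obtaining $Z_1$. Then replace each fibre of $Z_1$
over $S'$ by its convex hull, obtaining $Z$. Both complexes are cocompact,
since edge stabilizers are trivial and vertex stabilizers are finitely
generated. The fibres of $Z$ over $S$ are still connected. Indeed, let
$(p,q)\in Z$, so that $p\in[p_1,p_2]$ with $(p_i,q)\in Z_1$, and let
$(p,q_0)\in Z_1$. The part of $Z_1$ over $[p_i,p]$ is connected, so it meets
the fibre over every $q_1\in[q,q_0]$. Hence $(p,q_1)\in Z$. Thus $Z$ is a tree
of trees, and is simply connected.

An {\it $S$-wall} is a component of the fibre over the midpoint of an edge of
$S$; similarly for $S'$. Walls are finite trees. We shall modify $Z$ by {\it
collapses}, removing the orbit of an unmarked edge that lies in exactly one
square, together with the orbit of that square. A collapse keeps $Z$ simply
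connected. It shortens one orbit of walls and cuts another in two. Call a wall
{\it essential} if the action on the tree dual to its orbit has no fixed point.
It then defines a one-edge splitting. The tree dual to all $S$-walls maps to
$S$. So essential $S$-walls exist, and by (B):
\begin{equation}\label{walls}
\text{if they form $k$ orbits, each is within $O(k)$ of $S$.}
\end{equation}
The same holds for $S'$. Note that every loop group is elliptic in the
splitting of a wall that crosses no marked edge.

\smallskip
{\it Case 1: there is no free splitting in which all loop groups are elliptic.}
Collapse as long as possible. Every essential wall crosses a marked edge, so by
\eqref{walls} there are essential walls $W$ and $W'$ of the two kinds within
$O(N_1)$ of $S$ and $S'$ respectively.

Remove from $Z/B$ small neighbourhoods of the vertices, of the marked edges,
and of the edges that do not lie in exactly two squares. What is left is a
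compact surface $\Sigma$. All leaves of the walls that meet $\Sigma$ lie on
marked edges. Hence these walls have $O(N_1)$ leaves, branch points and marked
points in $Z/B$, and the walls of each kind meet $\Sigma$ in $O(N_1)$ disjoint
arcs. By a theorem of Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW},
given two systems of disjoint proper arcs on a compact surface, $k$ arcs in
all, there is a homeomorphism fixing the boundary pointwise which moves the
second system so that it crosses the first $O(k^4)$ times. The constant does
not depend on the surface. Let $f$ be such a homeomorphism of $\Sigma$.

Replace a smaller neighbourhood of each vertex of $Z/B$ by the mapping cylinder
of a map from its link to a rose representing its stabilizer. This gives a
complex $K$ with $\pi_1K=B$. Extend $f$ to $K$ by the identity. As $f$ fixes
the roses and the marked edges, it induces a twist in $\Tw(\cR)$, whose
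automorphism $\alpha$ carries the splitting of $W'$ to that of $f(W')$.

The trees $W$ and $f(W')$ cross at $k=O(N_1^4)$ points. Cutting $K$ along $W$
cuts $f(W')$ into $k+1$ trees. By van Kampen's theorem there is a marked graph
mapping to $K$ that crosses $W$ once and each of these trees once. By (B) the
splittings of $W$ and $f(W')$ are within $O(k+1)$. So
$d(S,\alpha S')=O(N_1^4)$.

\smallskip
{\it Case 2: all loop groups are elliptic in a one-edge splitting $U$.} Map $V$
to $U$ so that all displacements are zero, and repeat the construction of $Z$
for the pair $S,U$. No $U$-wall crosses a marked edge. Collapse one orbit at a
time. If an essential $S$-wall without marked edges ever appears after a
collapse, then at the first such moment there are at most $N_1+1$ orbits of
essential $S$-walls; before any collapse there is just one. If none appears,
the process ends when the $U$-walls have no leaves. There are then no squares,
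so an essential $U$-wall is disjoint from all $S$-walls. In both cases
\eqref{walls} shows that $S$ is within $O(N_1)$ of a splitting in which all
loop groups are elliptic. The same is true of $S'$.

Let $A_1,\ldots,A_k$ be the smallest free factor system containing conjugates
of all loop groups. Each of the two splittings just found refines to a free
splitting whose nontrivial vertex groups are the conjugates of the $A_i$. A
maximal tree in the quotient graph gives a decomposition
$B=A_1'*\cdots*A_k'*F_l$ with $A_i'$ conjugate to $A_i$. By (B), the
star-shaped splitting defined by this decomposition is within $O(1)$ of the
refinement. Any two such decompositions differ by an automorphism $\alpha$ that
acts on each $A_i$ as a conjugation. It occurs in a twist from $\Tw(\cR)$, and
$d(S,\alpha S')=O(N_1)$.
\end{proof}

\section{Shortening a pair of bases}

\begin{Th}\label{shorten}
For every $m$ there is a computable $D$ with the following property. Suppose
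that we are given a basis $z'$ of $B$ with $d(z,z')>D$, at most $m$ further
bases, and at most $m$ connected folded graphs over $z$, each having at most
$m$ arcs and representing a proper, possibly trivial, free factor. Then there
is a map $\varphi:B\to B$ with $\varphi(1)=1$ and
$\varphi(g\inv)=\varphi(g)\inv$ such that

{\em(i)} $\varphi(e_1\cdots e_t)=\varphi(e_1)\cdots\varphi(e_t)$ for every
legal path with arcs $e_1,\ldots,e_t$ in one of the graphs;

{\em(ii)} $\varphi$ fixes $z$, and takes $z'$ and the further bases to bases;

{\em(iii)} $d(z,\varphi(z'))<d(z,z')$.
\end{Th}

\begin{proof}
Applied to the subtree of $T$ spanned by the nodes $1,g,gh$, condition (i)
gives $\varphi(gh)=\varphi(g)\varphi(h)$. After adding boundedly many such
trees to the data, we may therefore replace each basis by a conjugate of least
total length. The rose whose petals read this basis is then foldable.

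\smallskip
1) {\it Levels.} Let $\Gamma'$ be the rose of $z'$, and fix a sequence of folds
from $\Gamma'$ to $R$. If $D$ is large in terms of a number $J$, this sequence
contains graphs $\Gamma'=G_J\to\cdots\to G_0=R$ with
$d(G_s,G_t)\ge D_0|t-s|$. Theorem \ref{levels} gives natural arcs $\om_s$ of
$G_s$ such that $\om_{s+1}$ fills over $\om_s$ and $|\om_{s+1}|\ge|G_s|$. We
measure depth with these words. A word of depth at least $s+2$ is longer than
$2|G_s|$. Call a reduced word {\it $s$-legal} if it labels a path in $G_s$. It
is then $s'$-legal for all $s'\le s$.

We shall pass three times to a subinterval of $[1,J]$, each time avoiding
boundedly many values. The last subinterval will only need to exceed a bounded
length. This determines $J$, and hence $D$, computably. Let $c$ be the constant
of Lemma \ref{cover} for graphs with at most $3r$ arcs or as many arcs as the
given ones.

\smallskip
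2) {\it Deep bases.} The depth of a rose is the largest depth of a petal.
Choose a long interval $[j_0,j]$ containing the depth of none of our roses.
Call a basis {\it deep} if this depth exceeds $j$. The basis $z'$ is deep.

Fold the rose of each deep basis to a graph $H$ with $|H|=|\om_{j-2}|$, using
the fixed sequence in the case of $z'$. The nodes of $H$ are the vertices of
valence at least three and the image of the base point. Some path $\Pi$ in $H$
reads $\om_j$. By Lemma \ref{bcc}, all copies of $\om_{j-1}^{\pm1}$ in $\Pi$
follow the same path in $H$, except for their first and last $2|H|$ edges. We
call this path the {\it common part}. The closed subpaths of $\Pi$ between the
copies of any one of its vertices generate a filling subgroup. Therefore $\Pi$
traverses every arc of $H$ completely, and all these arcs are $j$-legal. A path
reading $\om_{j-3}$ is too short to cover $H$. So, by Lemma \ref{cover}, $H$
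has an arc of depth at least $j-3-c$.

The graphs $H$ and the given folded graphs will be called {\it objects}. We
shall prove (i) for all of them.

\smallskip
3) {\it Light and heavy arcs.} The {\it legal depth} of a directed arc is the
largest $s$ such that it has an $s$-legal prefix of depth at least $s$. Choose
a long interval $[p,q]\subseteq[j_0,j-4-c]$ containing no depth and no legal
depth of an arc of an object. An arc is {\it light} if its depth is less than
$p$, and {\it heavy} otherwise. A directed arc is {\it special} if its legal
depth exceeds $q$. Each $H$ has heavy arcs, and they are special in both
directions.

A given folded graph extends to a marked graph by attaching at least one loop.
So in every object the light arcs form a subgraph of a marked graph that does
not contain its core. By Lemma \ref{cover},
\begin{equation}\label{light}
\text{legal paths along light arcs have depth less than $p+c$.}
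\end{equation}

Let $V$ be the set of special directed arcs, and let $h=q-2$. For $e\in V$ let
$\eps(e)$ be the shortest prefix of $e$ of depth at least $h$. It is $q$-legal,
and has depth exactly $h$ by (D).

\smallskip
4) {\it The twist.} A {\it turn} is a relation $(e,k,e')$, where $e,e'$ are
special arcs of one object, $k$ is a path along light arcs from the origin of
$e$ to that of $e'$, and $e\inv ke'$ is legal. The turn is $s$-legal if
$\eps(e)\inv k\,\eps(e')$ is. The set of twists that satisfy all $s$-legal
turns increases with $s$. By Lemma \ref{chain} it is constant on a long
interval $[\ell,\ell']\subseteq[p+c,h-4]$. Put $b=\ell+3$.

An {\it overlap} is a relation $(e,\tau,e')$ such that $\eps(e)=\tau\rho$
without cancellation, $\tau$ has depth less than $b$, and $\rho$ and $\eps(e')$
have a common prefix of depth at least $h-1$.

\begin{Claim}\label{displacement}
For $s\in\{b,\ell'\}$ there are a one-edge splitting $S_s$ of $G_s$ and a map
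from $V$ to its vertices for which all overlaps and all $\ell'$-legal turns
have displacement $O(1)$.
\end{Claim}

\begin{proof}
For each natural arc of $G_s$, count its edges that are covered by occurrences
of $\om_b^{\pm1}$ inside this arc. Let $f$ be an arc with the largest count
$\nu$. As $\om_s$ contains $\om_b^{\pm1}$, we have $\nu\ge|\om_b|$. The set $E$
of edges of $G_s$ that lie on paths reading $\om_b^{\pm1}$ thus has at most
$9r\nu$ elements. Let $S_s$ be the splitting defined by an edge of $f$. A legal
path of depth less than $b$ never traverses $f$ completely, so it has length at
most $2$ in $S_s$.

Consider two lifts to the universal cover of $G_s$ of a segment of depth at
least $h-1$. They meet, by Lemma \ref{bcc}. Before that, each complete
traversal of $f$ by one of them accounts for $\nu$ edges whose lifts are
distinct and project into $E$. By the same lemma there are at most $18r$ such
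traversals. Hence the origins of the two lifts are within $O(1)$ in $S_s$.

For $e\in V$, choose a lift of the segment $[1,\eps(e)]$, and map $e$ to the
image of its origin in $S_s$. For an overlap, compare the lifts of $\rho$ and
$\eps(e')$ on their common prefix. For a turn, compare a lift of
$\eps(e)\inv k\,\eps(e')$ with the lifts of $\eps(e)$ and $\eps(e')$. Both
$\tau$ and $k$ have depth less than $b$, so the claim follows.
\end{proof}

By Theorem \ref{twist} and the choice of $[\ell,\ell']$, there is a twist
$(\alpha,(a_e))$ that satisfies all overlaps and all $\ell$-legal turns, with
\begin{equation}\label{near}
d(G_b,\alpha G_{\ell'})\le D_1 .
\end{equation}
The bound $D_1$ depends on $m$, but not on the lengths of our intervals.

\smallskip
5) {\it The map $\varphi$.} A {\it long piece} of a directed segment of $T$ is
a maximal $\ell$-legal subsegment which has depth at least $h$. No long piece
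contains another, so they are linearly ordered. An {\it anchor} of a long piece
$\sigma=[u,v]$ is a pair $(u',e)$, with $u'\in\sigma$ and $e\in V$, such that
$[u,u']$ has depth less than $b$ and the label of $[u',v]$ begins with
$\eps(e)$. Identifying the vertices of $T$ with the elements of $B$, put
$$
\theta(\sigma)=u'a_e\inv\alpha(u')\inv
$$
if $\sigma$ has an anchor $(u',e)$, and $\theta(\sigma)=u\,\alpha(u)\inv$ if it
has none. This is well defined. Indeed, let $(u'\tau,e')$ be another anchor, no
closer to $u$ than $u'$. Then $(e,\tau,e')$ is an overlap by (D), and the
equality $\alpha(\tau)=a_e\tau a_{e'}\inv$ says that the two values agree.

Let $\delta(\sigma)=\theta(\sigma)\theta(\bar\sigma)\inv$, where the bar
reverses the direction. Then $\delta(\bar\sigma)=\delta(\sigma)\inv$, and
translating a segment by $g$ conjugates $\delta$ of its long pieces by $g$.
Define
$$
\varphi(g)=\delta(\sigma_1)\cdots\delta(\sigma_t)\,g,
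$$
where $\sigma_1,\ldots,\sigma_t$ are the long pieces of $[1,g]$ in order. We
have $\varphi(g\inv)=\varphi(g)\inv$, and $\varphi$ fixes all words of depth
less than $h$. In particular, it fixes $z$, the light arcs, and the bases that
are not deep.

\begin{Claim}\label{mult}
Condition {\em(i)} holds in every object.
\end{Claim}

\begin{proof}
Write a legal path between nodes as $k_0e_1k_1\cdots e_tk_t$, where the $e_i$
are heavy arcs and the $k_i$ run along light arcs, and regard it as a segment
of $T$. We must show that the product of $\delta$ over its long pieces equals
the product over the long pieces of $e_1,\ldots,e_t$.

Let $\sigma$ be a long piece of the whole path. Call $\sigma\cap e_i$ {\it
substantial} if its depth is at least $\ell+2$. By (C) it is then a maximal
$\ell$-legal subsegment of $e_i$. If it contains an endpoint of $e_i$, then the
arc leaving that endpoint has legal depth at least $p$. This arc is therefore
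special, and $\sigma\cap e_i$ contains its $q$-legal prefix of depth at least
$q$. If it contains no endpoint, it equals $\sigma$. In both cases it is a long
piece of $e_i$. Conversely, by (C), each long piece of $e_i$ lies in exactly
one long piece of the whole path. So the long pieces of the $e_i$ fall into
consecutive groups, one for each $\sigma$, and it suffices to prove that
$\delta(\sigma)$ is the product of $\delta$ over its group.

A heavy arc contained in $\sigma$ is substantial, so the indices of the
substantial intersections form an interval $[i,i']$. It is nonempty, since
otherwise $\sigma$ would have depth at most $\ell+2$ by \eqref{light} and (D).
Put $\sigma_l=\sigma\cap e_l$. For $i\le l<i'$, the end of $e_l$ with
$\bar e_l$ is an anchor of $\bar\sigma_l$, and the origin of $e_{l+1}$ with
$e_{l+1}$ is an anchor of $\sigma_{l+1}$. The turn $(\bar e_l,k_l,e_{l+1})$ is
$\ell$-legal, and our twist satisfies it. This means that
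$\theta(\bar\sigma_l)=\theta(\sigma_{l+1})$. The product over the group is thus
$\theta(\sigma_i)\theta(\bar\sigma_{i'})\inv$.

By symmetry it remains to check that $\theta(\sigma)=\theta(\sigma_i)$. If
$\sigma$ contains the origin of $e_i$, then the part of $\sigma$ before it has
depth at most $\ell+2<b$. So this origin with $e_i$ is an anchor of both
$\sigma$ and $\sigma_i$. Otherwise $\sigma$ and $\sigma_i$ begin at the same
point, and we show that they have the same anchors. Either they coincide, or
$\sigma_i$ has depth at least $q=h+2$. For an anchor $(u',e)$ of $\sigma$, the
initial part of $\sigma$ ending at $u'\eps(e)$ has depth at most $h+1$ by (D).
So it lies in $\sigma_i$.
\end{proof}

6) {\it Images of deep bases.} Let $H$ be the graph of a deep basis. Replacing
each arc $e$ by $\varphi(e)$ in the closed paths at the base point defines an
endomorphism $\beta$ of $B$. By Claim \ref{mult} it agrees with $\varphi$ on
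the basis. A heavy arc $e$ of $H$ is a single long piece with anchors at both
ends, so
\begin{equation}\label{heavy}
\varphi(e)=a_e\inv\alpha(e)\,a_{\bar e}.
\end{equation}

\begin{Claim}\label{auto}
The map $\beta$ is an automorphism, and $d(\alpha H,\beta H)=O(1)$.
\end{Claim}

\begin{proof}
Adjoin to $B$ a free generator $t_e$ for each directed heavy arc $e$ of $H$.
Let $\hat B$ be the group generated by the elements
$[e,g,e']=t_e\,g\,t_{e'}\inv$, $g\in B$. It is the fundamental group of $H$
with a cone attached to the origins of these arcs. Hence $\hat B=L*Q$, where
$L$ is generated by the $[e,k,e']$ with $k$ a path along light arcs from the
origin of $e$ to that of $e'$, and $Q$ is freely generated by the elements
$[e,e,\bar e]$, one for each heavy arc.

We show that no proper free factor $L'$ of $L$ contains all turns taken by
$\Pi$ between completely traversed heavy arcs. Suppose that $L'$ contains them,
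and put $M=L'*Q$. The word $\om_{j-1}$ contains ten non-overlapping copies of
$\om_{j-2}^{\pm1}$, each of length $|H|$. By \eqref{light} the fifth copy meets
a heavy arc $e_0$, which is therefore traversed within the common part. The
subpaths of $\Pi$ between the copies of the origin of $e_0$ are products of
heavy arcs and turns. So $M$ contains $[e_0,P,e_0]$ for a filling subgroup $P$.
Being a free factor, $M$ contains $[e_0,B,e_0]$. As $\Pi$ traverses every heavy
arc, $M$ also contains some $[e_0,g,e]$ for every $e$. Thus $M=\hat B$ and
$L'=L$.

The formula $\hat\alpha[e,g,e']=[e,a_e\inv\alpha(g)a_{e'},e']$ defines an
automorphism of $\hat B$. It fixes the turns of $\Pi$, which are $j$-legal and
hence $\ell$-legal. So the free factor $L\cap\hat\alpha(L)$ of $L$ is all of
$L$, and comparing ranks gives $\hat\alpha(L)=L$. Consequently the endomorphism
$\hat\beta$ that is the identity on $L$ and equals $\hat\alpha$ on $Q$ is an
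automorphism. By \eqref{heavy} it maps the free factor $[e_0,B,e_0]$ into
itself, hence onto itself, and acts there as $\beta$ up to conjugations. So
$\beta$ is an automorphism.

Finally, collapsing the light arcs of $H$ gives a free splitting that is
determined by $L$ and the generators of $Q$. Since
$\hat\alpha(L)=\hat\beta(L)$ and the two maps agree on $Q$, the marked graphs
$\alpha H$ and $\beta H$ collapse to the same splitting.
\end{proof}

This proves (ii). For (iii), take the graph $H$ of $z'$. It lies between
$\Gamma'$ and $G_{\ell'}$ in the fixed sequence of folds, since
$|H|\ge|G_{j-3}|$. By \eqref{near}, Claim \ref{auto} and (A),
\begin{align*}
d(z,\varphi(z'))=d(R,\beta\Gamma')
&\le d(R,G_b)+d(G_{\ell'},H)+d(H,\Gamma')+D_1+O(1)\\
&\le d(R,\Gamma')-d(G_b,G_{\ell'})+D_1+O(1).
\end{align*}
As $d(G_b,G_{\ell'})\ge\ell'-b$, this is less than $d(z,z')$ once $\ell'-\ell$
exceeds a bounded number. Theorem \ref{shorten} is proved.
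\end{proof}

\section{The primitive length in a free group}

\begin{Th}\label{main}
For every $n\ge2$ there is an algorithm that decides whether a finite system of
equations with constants in $F_n$ has a solution satisfying finitely many given
conditions of the form
$$
(y_1,\ldots,y_n)\text{ is a basis of }F_n\quad\text{and}\quad
g\in\str{y_1,\ldots,y_r},
$$
where $y_1,\ldots,y_n,g$ are variables and $1\le r\le n$.
\end{Th}

\begin{proof}
A {\it system} will mean finitely many variables, finitely many equations
$w_1w_2w_3=1$, where each $w_i$ is a variable, its inverse or $1$, and a finite
rooted tree whose vertices are $n$-tuples of variables, called {\it frames}.
Each edge $(Y,Y')$ of the tree carries one of the following {\it steps}:
\begin{itemize}
\item[(N)] $Y'$ is obtained from $Y$ by a specified elementary Nielsen
transformation or permutation;
\item[(M$_r$)] a specified variable $g$ lies in $\str{y_1,\ldots,y_r}$, and
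$Y'$ is obtained from $Y$ in a specified one of two ways: by replacing
$y_{r+1}$ with $y_{r+1}g$, or by conjugating $y_1,\ldots,y_r$ by $g$;
\item[(E$_r$)] $\str{y_1,\ldots,y_r}=\str{y_1',\ldots,y_r'}$, and $y_i'=y_i$
for $i>r$.
\end{itemize}
The equalities between words that occur here are included among the equations.
A {\it solution} is an assignment in $F$ that satisfies the equations and the
steps and makes the root a basis. All frames are then bases. Automorphisms of
$F$ permute the solutions, so any one frame may be assumed to equal $X$. In
particular, constants can be written as words in the root. Join each tuple in
the theorem to the root by a step (E$_n$), and to a new frame by a step
(M$_r$). We see that it suffices to decide whether a system has a solution.

A free factor of $F$ of rank $r$ lies in no other subgroup of rank at most $r$.
This has the following consequence.

\smallskip
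(R) {\it If the equations hold, one of $Y,Y'$ is a basis, and
$y_1,\ldots,y_r,g$ lie in a subgroup of rank at most $r$, then the step
{\em(M$_r$)} holds.}

\begin{Lem}\label{close}
Let $r\ge2$ be the largest index of an {\em E}-step in a solvable system, and
fix a step $(Y,Y')$ of type {\em(E$_r$)}. In some solution, the first $r$
entries of $Y$ and of $Y'$ are at a bounded distance, as bases of the group
that they generate.
\end{Lem}

\begin{proof}
Take a solution in which this distance is least, and assume that $Y=X$. Let
$z,z'$ be the two bases and $B=\str z$. Every reduced word has a unique form
$w=b_0t_1b_1\cdots t_kb_k$ with $b_i\in B$, possibly trivial, and
$t_i\in\{x_{r+1},\ldots,x_n\}^{\pm1}$. Given $\varphi$ as in Theorem
\ref{shorten}, put
$$
\Phi(w)=\varphi(b_0)t_1\varphi(b_1)\cdots t_k\varphi(b_k).
$$
We list data of bounded size for that theorem which ensure that $\Phi$ takes
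our solution to a solution.

For an equation $w_1w_2w_3=1$ we have $w_i=u_i\inv b_iu_{i+1}$ without
cancellation, with indices modulo $3$, where $b_i\in B$, $b_1b_2b_3=1$, and
each $u_i$ is empty or begins with a letter outside $B$. Put the tripod of
$b_1,b_2,b_3$ in the list. Then $\Phi$ preserves the equation.

For a step (M$_s$) or (E$_s$), let $B'$ be the free factor generated by the
first $s$ entries of its frames, and let $\Delta$ be its based Stallings graph.
It has at most $3s$ arcs. Consider the components of the subgraph formed by the
edges labelled in $z$. Each represents a free factor of $B$. As their nodes
take the nodes of $\Delta$ and the endpoints of the other edges. Components
without a node of $\Delta$ are single arcs, for which (i) is automatic. There
are boundedly many other components, each with boundedly many arcs. Put them in
the list, except for those that represent $B$, which are copies of the rose
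$R$.

Relabel each arc $e$ of a component other than $R$ by $\varphi(e)$. By (i),
$\Phi(B')$ consists of labels of closed paths in the relabelled graph, so it
lies in a subgroup of rank at most $s$. If no component is $R$, then $\Phi$ is
a homomorphism on $B'$, and it preserves a step (E$_s$). If some component is
$R$ and the step is (E$_s$), then $s\le r$ forces $B'=uBu\inv$, where $u$ is
empty or ends with a letter outside $B$. We have
$\Phi(ubu\inv)=\Phi(u)\varphi(b)\Phi(u)\inv$ for $b\in B$. Put the two bases of
$B$ defined by this step in the list. Then $\Phi$ preserves the step by (ii).

Since $\Phi(Y)=Y$, we can move along the tree from $Y$, using (R) at the
M-steps, and conclude that all steps hold and all frames are bases. If
$d(z,z')$ exceeded the bound of Theorem \ref{shorten}, then (iii) would
contradict the choice of the solution.
\end{proof}

\begin{Lem}\label{steps}
Let two bases $Y,Y'$ of $F$ satisfy {\em(E$_r$)}, $r\ge2$, and let their first
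$r$ entries be at distance at most $D$. Then they are joined by $O(D+1)$ steps,
none of type {\em(E$_s$)} with $s\ge r$, whose form ensures that they fix the
last $n-r$ entries and preserve the group $B$ generated by the first $r$.
\end{Lem}

\begin{proof}
Join the two roses by a sequence of $O(D+1)$ marked graphs for $B$, with all
valences at least three, in which consecutive graphs share a one-edge
splitting. Each maximal tree of such a graph gives a basis of $B$. Two bases
from the same graph differ by $O(1)$ steps (N) and a conjugation, which is a
step (M$_r$).

If the shared splitting is an amalgam $P*Q$, then after a conjugation and
permutations the bases from both graphs consist of a basis of $P$ and a basis
of $Q$. They differ by two E-steps of smaller index. Otherwise choose maximal
trees that avoid the edge of the splitting. After a conjugation and
permutations, both bases consist of a basis of the vertex group $A$, of rank
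$r-1$, and one more element. These elements $t,t'$ satisfy
$t'\in At^{\pm1}A$. So we need a step (E$_{r-1}$), two steps (M$_{r-1}$), and
$O(1)$ steps (N).
\end{proof}

Given a system, choose an E-step of the largest index $r$. If $r=1$, it says
that $y_1'=y_1^{\pm1}$, and we replace it by a step (N) in the two possible
ways. If $r\ge2$, we replace it, using new variables, by each of the finitely
many chains of steps allowed by Lemmas \ref{close} and \ref{steps}. The system
is solvable if and only if one of the new systems is. In each of these there
are fewer steps (E$_r$), and all new E-steps have smaller index. So the process
ends with finitely many systems without E-steps.

In such a system set the root equal to $X$. For each step (M$_r$) choose, in
all possible ways, a connected based graph of rank $r$ with at most $3r$ arcs,
labelled by new variables. Replace the membership condition by the constraints
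that $y_1,\ldots,y_r,g$ label closed paths at the base point. This gives
finitely many path systems. By (R), a solution of any of them solves our
system. Conversely, a solution of our system gives a good solution of one of
them, by taking the Stallings graphs of the free factors
$\str{y_1,\ldots,y_r}$. Theorem \ref{paths} completes the proof.
\end{proof}

\begin{Cor}\label{length}
For every $n\ge2$ there is an algorithm that computes the primitive length of
an element of $F_n$ and finds a shortest factorization into primitive elements.
The function $N\mapsto\max\{l_P(w):|w|=N\}$ is recursive.
\end{Cor}

\begin{proof}
For $w\ne1$ and $k=1,2,\ldots,|w|$, apply Theorem \ref{main} to the equation
$w=p_1\cdots p_k$, where each $p_i$ is the first entry of a basis. The least
$k$ for which there is a solution is $l_P(w)$, and a solution is then found by
enumeration. The last statement follows at once.
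\end{proof}

The vertices of the {\it free factor graph} are the conjugacy classes of proper
nontrivial free factors of $F_n$. Two are adjacent if they have representatives
one of which contains the other. For $n\ge3$ this graph is connected.

\begin{Cor}
For every $n\ge3$ there is an algorithm that computes the distance between two
given vertices of the free factor graph of $F_n$.
\end{Cor}

\begin{proof}
Describe each vertex of a path of length $k$ by an initial segment of a basis;
for the two given vertices such bases are found by enumeration. There are
finitely many choices for the ranks and for the directions of the inclusions.
Each inclusion says that the generators of one factor, conjugated by a common
element, lie in the other. So Theorem \ref{main} decides whether the two
vertices are joined by a path of length $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Asc} D. Ascari, {\it A fine property of Whitehead's algorithm},
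arXiv:2110.11936.

\bibitem{BST} V. Bardakov, V. Shpilrain, V. Tolstykh, {\it On the palindromic
and primitive widths of a free group}, J. Algebra {\bf 285} (2005), 574--585.

\bibitem{BF} M. Bestvina, M. Feighn, {\it Subfactor projections}, J. Topol.
{\bf 7} (2014), 771--804.

\bibitem{BM} M. Brandenbursky, M. Marcinkowski, {\it Aut-invariant norms and
Aut-invariant quasimorphisms on free and surface groups}, Comment. Math. Helv.
{\bf 94} (2019), 661--687.

\bibitem{CG} A. Clifford, R. Z. Goldstein, {\it Subgroups of free groups and
primitive elements}, J. Group Theory {\bf 13} (2010), 601--611.

\bibitem{Coo} D. Cooper, {\it Automorphisms of free groups have finitely
generated fixed point sets}, J. Algebra {\bf 111} (1987), 453--456.

\bibitem{DFNT} V. Diekert, A. E. Frid, S. Natterer, A. Thumm, {\it Twisted
equations and palindrome length}, arXiv:2610.14536.

\bibitem{DGH} V. Diekert, C. Guti\'errez, C. Hagenah, {\it The existential
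theory of equations with rational constraints in free groups is
PSPACE-complete}, Inform. and Comput. {\bf 202} (2005), 105--140.

\bibitem{FW} F. Fournier-Facio, R. D. Wade, {\it Aut-invariant quasimorphisms
on groups}, arXiv:2211.00800.

\bibitem{Gui} V. Guirardel, {\it C\oe ur et nombre d'intersection pour les
actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. {\bf 38}
(2005), 847--888.

\bibitem{GL} V. Guirardel, G. Levitt, {\it McCool groups of toral relatively
hyperbolic groups and stabilizers of automorphisms}, Algebr. Geom. Topol.
{\bf 15} (2015), 3485--3534.

\bibitem{HM} M. Handel, L. Mosher, {\it The free splitting complex of a free
group, I: hyperbolicity}, Geom. Topol. {\bf 17} (2013), 1581--1672.

\bibitem{HM3} M. Handel, L. Mosher, {\it Relative free splitting complexes III:
stable translation lengths and filling paths}, arXiv:2503.07532.

\bibitem{KM} O. Kharlampovich, A. Myasnikov, {\it Definable sets in a
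hyperbolic group}, Internat. J. Algebra Comput. {\bf 23} (2013), 91--110.

\bibitem{Liao} J. Liao, {\it Palindromic length in free groups: reflections,
noncrossing matchings, and Catalan forms}, arXiv:2609.17027.

\bibitem{Lot} M. Lothaire, {\it Combinatorics on Words}, Addison-Wesley, 1983.

\bibitem{Mak} G. S. Makanin, {\it Equations in a free group}, Izv. Akad. Nauk
SSSR Ser. Mat. {\bf 46} (1982), 1199--1273.

\bibitem{MSTW} J. Matou\v sek, E. Sedgwick, M. Tancer, U. Wagner,
{\it Untangling two systems of noncrossing curves}, Israel J. Math. {\bf 212}
(2016), 37--79.

\bibitem{Pl} W. Plandowski, {\it Satisfiability of word equations with
constants is in PSPACE}, J. ACM {\bf 51} (2004), 483--496.

\bibitem{RS} E. Rips, Z. Sela, {\it Structure and rigidity in hyperbolic groups
I}, Geom. Funct. Anal. {\bf 4} (1994), 337--371.

\bibitem{SW} P. V. Silva, P. Weil, {\it On an algorithm to decide whether a
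free group is a free factor of another}, Theor. Inform. Appl. {\bf 42} (2008),
395--414.

\end{thebibliography}

\end{document}
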